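# The existence of designs in polar spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a prime power $q$ and integers $k>t\ge1$. We prove that in every finite classical polar space over $\mathbb F_q$ of sufficiently large rank $n$, a $t$-$(n,k,\lambda)$ design exists whenever the obvious necessary conditions hold. This covers all $\lambda$ simultaneously, and in particular gives Steiner systems of every strength. We also show, uniformly in $q$, that nontrivial designs with at most $q^{(2t+1)n}$ blocks exist for all $k>t$ and $n\ge ck^2$.

## 1. Introduction

Let $\mathcal P$ be a finite classical polar space of rank $n$ over $\mathbb F_q$, with ambient vector space $V$. We write *isotropic* for totally isotropic, or totally singular in the quadratic case. Let $X_s$ be the set of isotropic $s$-dimensional subspaces. Put $[x]=(q^x-1)/(q-1)$, and write $[x]!$ and ${x\brack y}$ for the corresponding factorials and binomial coefficients. Each member of $X_s$ lies in
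$$\nu(s,r)={n-s\brack r-s}\prod_{i=s}^{r-1}(q^{n-i+e}+1)$$
members of $X_r$, where $e\in\{0,\pm\frac12,\pm1\}$ depends on the type of $\mathcal P$.

A *$t$-$(n,k,\lambda)$ design* is a subset of $X_k$ such that every member of $X_t$ lies in exactly $\lambda$ of its members. Repeated blocks are not allowed, so $\lambda\le\lambda_{\max}:=\nu(t,k)$. The design is *nontrivial* if $0<\lambda<\lambda_{\max}$, and is a *Steiner system* if $\lambda=1$. Counting the blocks through an $s$-space shows that $\lambda$ must be *admissible*:
$$\lambda_s:=\lambda\,\nu(s,t)\Big/{k-s\brack t-s}\in\mathbb Z\qquad(0\le s\le t).$$

**Previous results.** The best general existence theorem is due to Weiß [15]. If $k>\frac{21}2t$ and $n\ge ck^2$, it gives a design with at most $q^{21nt}$ blocks, for some $\lambda$ exponentially large in $nt$. Kiermaier, Schmidt and Wassermann [12] found many $2$-designs of small rank by computer.

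For Steiner systems with $t\ge2$, the known results are mostly negative. Schmidt and Weiß [13] excluded almost all cases with $k=n$. Xu, Feng and Yu [16] excluded further cases, including $k=n-1$ for $n\ge5$, and asked which parameters with $2\le t<k<n-1$ admit a Steiner system.

In vector spaces without a form, Keevash, Sah and Sawhney [11] proved that the divisibility conditions suffice for fixed $\lambda$ and large dimension. Weiß [15] left open whether their approach extends to polar spaces.

**New results.**

**Theorem 1.** *For every prime power $q$ and all $k>t\ge1$ there is $n_0$ with the following property. In every finite classical polar space of rank $n\ge n_0$ over $\mathbb F_q$, and for every integer $0\le\lambda\le\lambda_{\max}$, a $t$-$(n,k,\lambda)$ design exists if and only if $\lambda$ is admissible.*

If $k-i$ divides $n-i$ for all $0\le i<t$, then ${k-s\brack t-s}$ divides ${n-s\brack t-s}$ for all $s$. Hence **Steiner systems exist in all six types of polar space for all large $n\equiv k\pmod{\operatorname{lcm}(k,k-1,\dots,k-t+1)}$.** We know of no earlier example with $2\le t<k<n$. Theorem 1 answers the question of [16] in large rank.

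The threshold $n_0$ depends on $q$. Our second theorem is uniform in $q$ and strictly contains Weiß's theorem.

**Theorem 2.** *There are absolute constants $c_1,c_2$ such that, for all $q$, all $k>t\ge1$ and all $n\ge c_2k^2$, a $t$-$(n,k,\lambda)$ design in $\mathcal P$ exists for every admissible $\lambda$ with*
$$\min(\lambda,\lambda_{\max}-\lambda)\ge (nq^{k^2})^{c_1}.$$
*In particular, there is a nontrivial design with at most $q^{(2t+1)n}$ blocks.*

**Method and credit.** We use the absorption framework developed by Keevash [9,10], Glock, Kühn, Lo and Osthus [8], and Delcourt and Postle [4]. The gluing of trades follows [3,10]. The ideas of generating a lattice modulo a decoding constant, and of using randomly rotated sparse structures, come from [10,11].

Three ingredients are new. We construct signed designs in polar spaces using the Bruhat decomposition (Section 3). We build gadgets whose roots need not span an isotropic space (Section 6). Finally, we take the reserve to be a union of smaller polar spaces, whose symmetry makes the absorber short to construct (Section 7).

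## 2. Notation and tools

For even $q$ the parabolic polar space is isomorphic to the symplectic one. We may therefore assume that the associated sesquilinear form $\beta$ is nondegenerate. We use Witt's theorem and the Bruhat decomposition freely; see [2,14].

Put $N=|V|$, so that $q^{2n}\le N\le q^{2n+2}$. With an absolute implied constant,
$$\nu(s,r)=q^{O(k^2)}N^{r-s}\qquad(0\le s\le r\le2k).\tag{1}$$
Consequently, if $Z$ is a uniformly random isotropic $r$-space containing a given isotropic space $U$, with $r\le 2k$, then every subspace $Y$ satisfies
$$\Pr(Y\subseteq Z)\le q^{O(k^2)}N^{\dim(Y\cap U)-\dim Y}.\tag{2}$$

Members of $X_t$ are *edges* and members of $X_k$ are *blocks*. A block contains $K={k\brack t}\ge3$ edges. We identify sets and multisets with formal sums, and write $\mathbf 1$ for the sum of all edges. Let $\partial B$ be the sum of the $t$-subspaces of $B$, extended linearly. A vector is *divisible* if it lies in $\partial\mathbb Z^{X_k}$. The *load* of a multiset $D$ of $k$-spaces is $\|\partial D\|_\infty$. A *packing* is a family of load at most $1$.

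We write $x\lesssim y$ if $x\le(nq^{k^2})^Cy$ for an absolute constant $C$.

Besides the inequalities of Chernoff and McDiarmid, we use two results.

**Rounding** (Beck–Fiala [1]). For every $x\in[0,1]^{X_k}$ there is a subset $D$ of the support of $x$ with $\|\partial D-\partial x\|_\infty\le K$.

**Matching theorem** (Ehard–Glock–Joos [6, Theorem 1.2]). Let $0<\delta<1$, put $\varepsilon=\delta/(50K^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be a $K$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$, and at most $\exp(\Delta^{\varepsilon^2})$ hyperedges. Consider at most $\exp(\Delta^{\varepsilon^2})$ nonnegative weight functions $\omega$ on the hyperedges, each with total weight $\omega(\mathcal H)\ge\Delta^{1+\delta}\max\omega$. Then some matching has weight $(1\pm\Delta^{-\varepsilon})\omega(\mathcal H)/\Delta$ for each of them.

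## 3. Signed designs

**Proposition 3.** *If $n\ge k(t+1)$ and $\lambda$ is admissible, then $\lambda\mathbf 1$ is divisible.*

*Proof.* Let $p$ be the characteristic. The vector $\lambda_{\max}\mathbf 1$ is divisible, and $\lambda_{\max}\equiv1\pmod p$ because $n>k$. So it suffices to solve $\partial\Phi=\lambda\mathbf 1$ over $\mathbb Z[1/p]$.

Choose mutually orthogonal hyperbolic pairs $(v_i,v_{2n+1-i})$ for $1\le i\le n$. Put $V_i=\langle v_1,\dots,v_i\rangle$ for $0\le i\le n$, and $V_i=V_{2n-i}^\perp$ for $n<i\le2n$. A *face* is a subset of $\{1,\dots,2n\}$ containing no pair $\{i,2n+1-i\}$.

Let $G$ be the unipotent radical of the stabiliser of the flag $(V_i)$. It is a $p$-group. By the Bruhat decomposition, the spaces $\langle v_i:i\in I\rangle$, with $I$ a face, represent the $G$-orbits on isotropic subspaces. We call $I$ the *type* of any $Y$ in the corresponding orbit. It is determined by $\dim(Y\cap V_i)=|I\cap\{1,\dots,i\}|$.

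If $Y$ has type $J$, then the $V_i$ induce a complete flag on $Y$. Counting reduced echelon forms shows that the subspaces of $Y$ have types $I\subseteq J$, and that the number of type $I$ is
$$w(I,J)=q^{|\{(x,y)\in I\times(J\setminus I)\,:\,y<x\}|}.$$

An *$s$-chain* is a $\mathbb Z[1/p]$-combination of faces of size $s$. Define
$$d_sJ=\sum_{I\subseteq J,\ |I|=s}w(I,J)\,I.$$
Let $\tau$ be the linear map sending each isotropic subspace to its type. It transforms the operation of summing all $s$-subspaces into $d_s$.

Call a sequence $(f_0,\dots,f_t)$, with $f_s$ an $s$-chain, *$k$-compatible* if
$$d_jf_s={k-j\brack s-j}f_j\qquad(j\le s\le t).$$
For any $k$-chain $\Phi$, counting subspaces shows that $(d_s\Phi)_{s\le t}$ is $k$-compatible. We call such sequences *realised*.

**Claim.** *For $k\ge t\ge0$ and $n\ge k(t+1)$, every $k$-compatible sequence is realised.*

We use induction on $t$. For $t=0$, take a multiple of any face of size $k$. Now let $t\ge1$. We may freely subtract realised sequences.

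Let $*$ denote union of faces, extended linearly. Every $r$-chain can be written uniquely as $f=\{1\}*f'+\{2n\}*f''+f^\circ$, where $f',f'',f^\circ$ involve only $2,\dots,2n-1$. The formula for $w$ gives
$$(d_sf)'=d_{s-1}f',\qquad(d_sf)''=q^{r-s}d_{s-1}f''.$$
Thus $(f'_s)_{s=1}^t$ and $(q^{s-k}f''_s)_{s=1}^t$ are $(k-1)$-compatible sequences in rank $n-1$. By induction they are realised by chains $\Phi'$ and $\Phi''$. Subtracting the sequence realised by $\{1\}*\Phi'+\{2n\}*\Phi''$ removes all faces containing $1$ or $2n$.

After $k$ such steps, the sequence involves only $k+1,\dots,2n-k$. All ranks used are at least $n-k\ge kt$, so induction applies at each step. Applying the claim for $(k,t-1)$ on the remaining vertices, we may also assume $f_0=\dots=f_{t-1}=0$. Then $d_jf_t=0$ for $j<t$.

Let $F=\{1,\dots,k-t\}$. For $F'\subseteq F$ and a face $I\subseteq\{k+1,\dots,2n-k\}$, the coefficient of $F'\cup I$ in $d_{|F'|+|I|}(F*f_t)$ is
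$$w(F',F)\,q^{|I|\,|F\setminus F'|}\,(d_{|I|}f_t)(I).$$
This vanishes if $|I|<t$. Hence $q^{-t(k-t)}F*f_t$ realises the sequence, proving the claim.

Now take $f_s=\lambda_s\tau(X_s)$. These are chains by admissibility. They are compatible because $(\lambda/\lambda_{\max})\tau(X_k)$ realises them over $\mathbb Q$. Realise them over $\mathbb Z[1/p]$, and spread each coefficient evenly over the corresponding $G$-orbit, whose size is a power of $p$. This gives a $G$-invariant $\Phi\in\mathbb Z[1/p]^{X_k}$ with $\tau(\partial\Phi)=\tau(\lambda\mathbf 1)$. Since $\tau$ is injective on invariant vectors, $\partial\Phi=\lambda\mathbf 1$. ∎

## 4. Decoders, generators and trades

We need an explicit form of the local decoders used in [7,15]. Put $R=q^{kt}[k]!$.

**Lemma 4.** *Let $T\subseteq Z$ have dimensions $t$ and $k+t$. There is an integer combination $\Psi_{T,Z}$ of the $k$-subspaces of $Z$, with coefficients of size at most $q^{O(k^2)}$, such that $\partial\Psi_{T,Z}=R\cdot T$.*

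*Proof.* Put $a=k-t$. Give each $B$ with $\dim(B\cap T)=t-i$ the integer coefficient
$$(-1)^iq^{kt-ia-\binom i2}\,[a]\,[a+i-1]!\,[t-i]!.$$
The resulting coefficient of $T$ is ${k\brack t}q^{kt}[a]![t]!=R$.

Let $T'\subseteq Z$ be a $t$-space with $\dim(T\cap T')=t-r$, where $r\ge1$. Working in $Z/T'$, the number of $B\supseteq T'$ with $\dim(B\cap T)=t-i$ is $q^{i(a-r+i)}{r\brack i}{k-r\brack a-r+i}$. So the coefficient of $T'$ is
$$q^{kt}[a]\,[k-r]!\sum_{i=0}^r(-1)^iq^{\binom i2-i(r-1)}{r\brack i}\prod_{h=1}^{r-1}[a+i-h].$$
The product is a polynomial of degree $r-1$ in $q^i$. The $q$-binomial theorem gives $\sum_i(-1)^iq^{\binom i2-ij}{r\brack i}=0$ for $0\le j<r$, so the sum vanishes. ∎

**Lemma 5.** *For each edge $T$, let $\mathcal Z(T)$ be a set of at least $\eta\,\nu(t,k+t)$ isotropic $(k+t)$-spaces containing $T$, where $\eta>0$. For every $f\in\mathbb R^{X_t}$ there is $x\in\mathbb R^{X_k}$ with*
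$$\partial x=f,\qquad\|x\|_\infty\le q^{O(k^2)}\|f\|_\infty/(\eta\lambda_{\max}).$$
*Every block in the support of $x$ lies in some $Z\in\mathcal Z(T)$ with $f(T)\ne0$.*

*Proof.* Take $x=\sum_T\frac{f(T)}{R|\mathcal Z(T)|}\sum_{Z\in\mathcal Z(T)}\Psi_{T,Z}$. A given block occurs for at most ${k+t\brack t}\nu(k,k+t)$ pairs $(T,Z)$. Now use (1). ∎

**Lemma 6.** *Let $W_1,\dots,W_u$ be nondegenerate subspaces of $V$ of rank at least $2k$, with each edge in at most $n$ of them. Call a subspace* local *if it lies in some $W_i$, and let $\Lambda$ be the lattice generated by the $\partial B$ for local blocks $B$. There are a set $Q$ of local blocks of load $\lesssim1$ and an integer $M\lesssim1$ such that every $J\in\Lambda$ with $\|J\|_\infty\le K$ equals $\partial\Phi$ for some $\Phi\in\mathbb Z^Q$ with $\|\Phi\|_\infty\le M$.*

*Proof.* Fix $W=W_i$, let $E$ be its number of edges, and put $\ell=\log_2R$. Let $\Gamma\le(\mathbb Z/R)^E$ be generated by the boundaries of the blocks of $W$. Some set $\mathcal S$ of at most $E\ell$ blocks generates $\Gamma$, and so does every image of $\mathcal S$ under an isometry of $W$.

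If $\Gamma'\le\Gamma$ has index $2^y$, each such image contains at least $y/\ell$ blocks with boundary outside $\Gamma'$. The isometry group is transitive on blocks. Hence a uniformly random block has boundary outside $\Gamma'$ with probability at least $y/(E\ell^2)$. Adjoining such a boundary lowers $y$ by at least $1$.

So each independent random block multiplies the expectation of $y$ by at most $1-1/(E\ell^2)$. It follows that $\lceil E\ell^2\ln(4E\ell)\rceil\lesssim E$ random blocks generate $\Gamma$ with probability at least $3/4$. By Chernoff's inequality, they also have load $\lesssim1$ with probability at least $3/4$. Fix such blocks.

Next, for each edge $T$ of $W$, independently choose a uniformly random isotropic $(k+t)$-space $Z_T$ with $T\subseteq Z_T\subseteq W$. By symmetry, an edge of $W$ lies in ${k+t\brack t}$ of these in expectation. By Chernoff's inequality we may assume that each edge lies in $\lesssim1$ of them.

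Let $Q$ consist of the generating blocks and all blocks in the spaces $Z_T$, over all $i$. Its load is $\lesssim1$. Given $J$, choose $\Phi_1\in\{0,\dots,R-1\}^Q$ with $\partial\Phi_1\equiv J\pmod R$. Then $J'=(J-\partial\Phi_1)/R$ is supported on local edges and has entries of size $\lesssim1$. Take $\Phi=\Phi_1+\sum_TJ'(T)\Psi_{T,Z_T}$, using one $Z_T$ for each local edge $T$. ∎

The following *basic trade* comes from Delsarte's rank-metric codes [5].

**Lemma 7.** *Let $B$ be a $k$-subspace of a $2k$-space $Z$. There are packings $\Upsilon^+\ni B$ and $\Upsilon^-$ of $k$-subspaces of $Z$, with $\partial\Upsilon^+=\partial\Upsilon^-$, such that each member of $\Upsilon^+$ meets each member of $\Upsilon^-$ in dimension at most $t$.*

*Proof.* Identify $Z$ with $\mathbb F_{q^k}^2$ and $B$ with the graph of the zero map. Let $\Upsilon^+$ consist of the graphs of the maps $\sum_{i<t}a_ix^{q^i}$ with $a_i\in\mathbb F_{q^k}$. Let $\Upsilon^-$ consist of the graphs of the maps $x^{q^t}+\sum_{i<t}a_ix^{q^i}$.

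A nonzero polynomial of degree at most $q^j$ has at most $q^j$ roots. This gives the intersection bound. It also shows that, for each $t$-space $T\le\mathbb F_{q^k}$, restriction maps either family injectively into $\operatorname{Hom}_{\mathbb F_q}(T,\mathbb F_{q^k})$. Both sets have size $q^{kt}$, so restriction is bijective. Thus each family covers exactly the $t$-dimensional graphs, once each. ∎

## 5. Proof of Theorem 2

We choose $c_2$ last, so large that each quantity $\lesssim1$ below is at most $q^n$. Take $Q$ and $M$ from Lemma 6 with $u=1$ and $W_1=V$.

If a multiset $\mathcal M$ of blocks has load at most $\mu$, then each $s$-space lies in $\lesssim\mu N^{\max(t-s,0)}$ of its members. Let $Z\supseteq U$ be random as in (2). Summing over the possible intersections with $U$ gives
$$\Pr(Z\text{ contains a member of }\mathcal M\text{ not contained in }U)\lesssim\mu/N.\tag{3}$$

**Reserving switches.** List each $B\in Q$ exactly $2M$ times. For each entry $B$ in turn, choose uniformly an isotropic $2k$-space $Z\supseteq B$ containing no previously reserved block other than possibly $B$. Reserve all blocks except $B$ of a basic trade in $Z$. Stop if the load of the reserved blocks exceeds $\mu=(nq^{k^2})^C$, where $C$ is a large absolute constant.

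Until we stop, (3) shows that at least half of all $Z\supseteq B$ are allowed. Fix an edge $T$. There are $\lesssim N^{t-s}$ entries with $\dim(B\cap T)=s$. By (2), each has $T\subseteq Z$ with conditional probability $\lesssim N^{s-t}$. These bounds sum to $\lesssim1$, independently of $C$. Each event $T\subseteq Z$ adds at most $2$ to the load at $T$. So for large $C$, Chernoff's inequality and a union bound show that the process finishes with load at most $\mu$ with positive probability.

Each entry gives a switch with two states, $\Upsilon^+\setminus\{B\}$ and $\Upsilon^-$, whose boundaries differ by $\partial B$. Different switches share no block. For each $B\in Q$, put $M$ of its switches in each state, and let $D_0$ be the resulting set of blocks. By changing states, we can add to $\partial D_0$ any divisible $J$ with $\|J\|_\infty\le K$.

**Rounding.** Let $x^0$ equal $\lambda/\lambda_{\max}$ on unreserved blocks and $0$ on reserved blocks. Then $f=\lambda\mathbf 1-\partial D_0-\partial x^0$ satisfies $\|f\|_\infty\le\mu$. By (3), at least half of the isotropic $(k+t)$-spaces through any edge contain no reserved block. Lemma 5 gives $x^1$, supported on unreserved blocks, with $\partial x^1=f$ and $\|x^1\|_\infty\lesssim1/\lambda_{\max}$.

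For $c_1$ large, $x^0+x^1\in[0,1]^{X_k}$. Round it to a set $D_1$ of unreserved blocks. The error $J=\lambda\mathbf 1-\partial D_0-\partial D_1$ satisfies $\|J\|_\infty\le K$, and it is divisible by Proposition 3. Changing switches removes the error and produces the design.

Finally, every multiple of $R$ is admissible. The least multiple $\lambda\ge(nq^{k^2})^{c_1}$ satisfies $\lambda\lesssim1$, so it lies in the stated range by (1). Its design has $\lambda|X_t|/K\lesssim q^{2nt}$ blocks, and hence at most $q^{(2t+1)n}$. ∎

## 6. Patterns

From now on $q,k,t$ are fixed and $n$ is large. Implied constants may depend on $q,k,t$, so $\lesssim1$ implies at most $n^{O(1)}$.

A *pattern* is a space $U\oplus F$, where $U$ is any subspace of $V$ and $F$ is an abstract $\mathbb F_q$-space. A subspace of the pattern is called *isotropic* if its projection to $U$ is isotropic. An *embedding* is an injective linear map $\phi:U\oplus F\to V$ that fixes $U$ pointwise and has $\phi(F)$ isotropic and orthogonal to $U$. Embeddings send isotropic subspaces to isotropic subspaces.

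We use two kinds of pattern. The *petal pattern* at an edge $T$ is $T\oplus\mathbb F_q^{k-t}$. The *flower pattern* is given by the next lemma.

**Lemma 8.** *Let $B$ be a block, and let $B_T\supseteq T$ be a block for each edge $T$ of $B$. Put $U=\sum_TB_T$ and $P=\sum_T(\partial B_T-T)$. There are a pattern $U\oplus F$ of dimension $O(1)$ and families $\mathcal Y^\pm$ of its isotropic $k$-subspaces such that:*

1. *$\partial\mathcal Y^+=\partial\mathcal Y^-+P$;*
2. *for $Y\in\mathcal Y^-$, the space $Y\cap U$ has dimension less than $t$ and lies in some $B_T$;*
3. *for $Y\in\mathcal Y^+$, either $\dim(Y\cap U)<t$, or $Y=T'\oplus(Y\cap F)$ for an edge $T'$ in the support of $P$;*
4. *if $B\cap B_T=T$ for all $T$, then $\mathcal Y^-$ is a packing.*

*Proof.* Start with a basic trade in $B\oplus F_0$, where $\dim F_0=k$. For each edge $T$ of $B$, let $C_T\in\Upsilon^-$ contain $T$. Then $C_T\cap B=T$, so the $C_T$ are distinct.

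For each $T$, add a new $k$-dimensional summand $F'_T$ and choose a $(k-t)$-space $F_{B,T}\le F'_T$. Copy the basic trade into $C_T\oplus F'_T$ by an isomorphism sending the pair $(B,C_T)$ to $(C_T,\,T\oplus F_{B,T})$. Add all these trades to the original one and cancel each $C_T$, which occurs once on each side.

In the trade added for $T$, every $t$-space outside $C_T$ projects nontrivially to $F'_T$, so it occurs in no other trade. Hence both sides remain packings. One side contains $B$, and the other contains all the spaces $T\oplus F_{B,T}$. Write $\Omega_B^+$ and $\Omega_B^-$ for their respective remaining members, and put $F_B=F_0\oplus\bigoplus_TF'_T$. In $B\oplus F_B$ we obtain
$$\partial B=\sum_T\partial(T\oplus F_{B,T})+\partial\Omega_B^--\partial\Omega_B^+.\tag{4}$$
By the packing property, no member of $\Omega_B^\pm$ contains an edge of $B$.

Perform the same construction for each $B_T$. Form $F$ from the direct sum of $F_B$ and the spaces $F_{B_T}$ by identifying $F_{B_T,T}$ with $F_{B,T}$ for each $T$. Subtract (4) from the sum of the corresponding identities for the $B_T$. This gives part 1, with
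$$\mathcal Y^-=\Omega_B^-\cup\bigcup_T\Omega_{B_T}^+,$$
and with $\mathcal Y^+$ consisting of $\Omega_B^+$, the $\Omega_{B_T}^-$, and the spaces $T'\oplus F_{B_T,T'}$ for $T'\ne T$.

Every member lies in $B\oplus F$ or in some $B_T\oplus F$, so it is isotropic. Parts 2 and 3 follow from the construction, since a subspace of $B$ of dimension less than $t$ lies in some $T$.

For part 4, the spaces $B_T\oplus F_{B_T}$ meet one another only inside $U$, and no member of $\mathcal Y^-$ contains a $t$-subspace of $U$. Also, $B_T\oplus F_{B_T}$ meets $B\oplus F_B$ in $T\oplus F_{B,T}$, which shares no $t$-space with a member of $\Omega_B^-$. ∎

Fix a constant $h$ bounding the dimension of all petal and flower patterns. All patterns below have dimension at most $h$. Let $b$ be the number of subspaces of $\mathbb F_q^h$.

The *norm* of a vector $v$ is the value of the quadratic form in the quadratic case, and $\beta(v,v)$ otherwise.

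**Lemma 9.** *(a) In an affine subspace of $V$ of codimension less than $n/2$, each value that the norm takes on $V$ is attained by a proportion at least $1/(2q)$ of the vectors.*

*(b) Let $Z\le V$ have dimension at most $n/4$, let $d\le h$, and let $x_1,\dots,x_d\in V$. There are $\Omega(q^{-d\dim Z}N^d)$ tuples with $v_j\in x_j+Z^\perp$ that span an isotropic space and are linearly independent modulo $Z$.*

*Proof.* (a) Write the affine subspace as $x+Y$. The space $Y$ meets a maximal isotropic subspace in dimension greater than $n/2>\dim Y^\perp$. So it contains a vector $y\notin Y^\perp$ of norm zero. At least half of the lines $z+\mathbb F_qy$ in $x+Y$ have $\beta(z,y)\ne0$, and the norm takes all its values on each such line.

(b) Choose the $v_j$ successively. The earlier vectors are independent modulo $Z$. Hence the conditions $v_j\in x_j+Z^\perp$ and $v_j\perp v_1,\dots,v_{j-1}$ define a nonempty affine subspace of codimension $\dim Z+j-1$. Apply (a) with norm zero, and discard the at most $q^{n/4+h}$ vectors of $Z+\langle v_1,\dots,v_{j-1}\rangle$. ∎

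Taking $Z=U$ and $x_j=0$, a pattern with $\dim F=d$ has $\Omega(N^d)$ embeddings.

We also need an upper bound. Let $Y\le U\oplus F$ have dimension $r$, with $\dim(Y\cap U)=s$. Then $\phi(Y)\supseteq Y\cap U$, and
$$O(N^{d-r+s})\text{ embeddings send }Y\text{ onto any given }r\text{-space}.\tag{5}$$
Indeed, there are $O(1)$ choices for $\phi|_Y$, and each determines $\phi$ on the $(r-s)$-dimensional projection of $Y$ to $F$.

A multiset of edges is *$\theta$-bounded* if every $(t-1)$-space lies in at most $\theta N$ of its members. Every $s$-space with $s<t$ then lies in $O(\theta N^{t-s})$ members.

A *task* is a pattern $U\oplus F$ together with a set $E$ of isotropic $t$-subspaces, none contained in $U$. Its *anchors* are the subspaces of the spaces $Y\cap U$ with $Y\in E$. In the *petal task* at $T$, the set $E$ consists of all $t$-subspaces of the petal pattern other than $T$.

**Lemma 10.** *There is a constant $C$ with the following property. Let $0<\eta\le1$ and $\theta\ge1/N$ satisfy $\theta':=\theta(C/\eta)^t\le1$. Consider a list of tasks such that each $S\in X_s$ with $s<t$ is an anchor of at most $\theta N^{t-s}$ of them. Suppose each task has at least $\eta N^{\dim F}$ permitted embeddings. Then we can choose permitted embeddings for which the sets $\phi(E)$ are pairwise disjoint and have $\theta'$-bounded union.*

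*Proof.* Put $g=C/\eta$ and treat the tasks in order. For $s\le t$, call $S\in X_s$ *full* if it lies in at least $\theta g^sN^{t-s}$ edges chosen so far. We follow this rule: no subspace $Y\not\subseteq U$ of a member of $E$ may be mapped to a full space.

Under this rule, a full space $S$ of dimension $s<t$ gains edges only from tasks of which it is an anchor. So each $S\in X_s$ with $s<t$ always lies in at most
$$\theta g^sN^{t-s}+b+b\theta N^{t-s}\le3b\theta g^sN^{t-s}$$
chosen edges. By double counting, $S$ lies in at most $3b^2N^{r-s}/g$ full $r$-spaces for $s<r\le t$.

By (5), the rule therefore excludes $O(N^{\dim F}/g)$ embeddings. For large $C$, a permitted embedding remains. Chosen edges are full because $\theta g^t\le1$, so the images are disjoint. The displayed bound with $s=t-1$ gives $\theta'$-boundedness. ∎

## 7. The reserve and the absorber

Let $\alpha>0$ be sufficiently small in terms of $q,k,t$. No implied constant below depends on $\alpha$. Put $m=\lceil\alpha n\rceil$ and $u=q^{(2t-1)m}$.

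Fix an orthogonal sum of $m$ hyperbolic planes in $V$. Let $Z_1,\dots,Z_u$ be its images under independent uniformly random isometries, and put $W_i=Z_i^\perp$. With probability $1-o(1)$:

* **(W1)** every isotropic $(t-1)$-space lies in $\Theta(q^m)$ of the $W_i$;
* **(W2)** every edge lies in at most $n$ of the $W_i$;
* **(W3)** any $b+h+1$ of the $Z_i$ have a direct sum.

To see this, note that by (1) an isotropic $s$-space with $s\le t$ lies in $W_i$ with probability $\Theta(q^{-2ms})$. Chernoff's inequality gives (W1). A given edge violates (W2) with probability at most $(O(q^{-m}))^n$, which suffices for a union bound.

By Witt's theorem and Lemma 9(a), every nonzero vector has an orbit of size $\Omega(N)$. So $Z_i$ meets a given subspace $Y$ nontrivially with probability $O(q^{2m}|Y|/N)$. Hence (W3) fails with probability at most $q^{O(m)}/N=o(1)$.

Fix such spaces, and define *local* and $\Lambda$ as in Lemma 6. The *reserve* $H$ is the set of local edges. Within each $W_i$, a $(t-1)$-space lies in $O(q^{-2m}N)$ edges. So by (W1), $H$ is $O(q^{-m})$-bounded.

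**Lemma 11.** *There is a constant $C_1$ with the following property. Let $\mathcal Y$ be a set of isotropic subspaces of a pattern $U\oplus F$, each of one of these two types:*

*(a) $\dim(Y\cap U)<t$;*

*(b) $Y=T\oplus(Y\cap F)$, where $T\subseteq U$ and $T\in H$.*

*Then at least $q^{-C_1m}N^{\dim F}$ embeddings make $\phi(Y)$ local for every $Y\in\mathcal Y$.*

*Proof.* For each $Y$ of type (b), choose $i(Y)$ with $Y\cap U\subseteq W_{i(Y)}$. Let $U'$ be the sum of $U$ and the corresponding spaces $Z_{i(Y)}$.

For the members of type (a), successively choose $i(Y)$ with $Y\cap U\subseteq W_{i(Y)}$ so that the sum
$$Z=U'\oplus\bigoplus_{Y\text{ of type (a)}}Z_{i(Y)}$$
is direct. To see that this is possible, use (W1) to find $h+1$ unused candidate indices. Suppose each candidate $Z_i$ met the current sum nontrivially. By (W3), that sum would contain $h+1$ vectors independent modulo the previously used $Z_j$. This contradicts $\dim U\le h$.

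For $Y$ of type (a), choose a linear map $g_Y:F\to U$ with
$$Y\subseteq(Y\cap U)+\{g_Y(f)+f:f\in F\}.$$
For each vector $f_j$ in a basis of $F$, require
$$\phi(f_j)\perp U',\qquad\phi(f_j)+g_Y(f_j)\perp Z_{i(Y)}\quad\text{for all $Y$ of type (a)}.$$
Since the sum is direct and $\beta$ is nondegenerate, these conditions define a coset of $Z^\perp$. Also $\dim Z\le h+2bm\le n/4$. Lemma 9(b) gives the required number of embeddings satisfying the conditions. For each of them, $\phi(Y)\subseteq W_{i(Y)}$ for both types of $Y$. ∎

**Lemma 12.** *Every divisible vector supported on $H$ belongs to $\Lambda$.*

*Proof.* For every edge $T$, choose a block $B_T\supseteq T$ whose other edges all lie in $H$. If $T\in H$, take a local block. Otherwise, apply Lemma 11 to the set $E$ of the petal task at $T$. Define a linear map by $\pi(T)=\partial B_T-T$.

For any block $B$, the vector $\pi(\partial B)$ is the vector $P$ of Lemma 8, and it is supported on $H$. By Lemma 11, some embedding of the flower pattern makes all members of $\mathcal Y^\pm$ local. Therefore
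$$\pi(\partial B)=\partial\phi(\mathcal Y^+)-\partial\phi(\mathcal Y^-)\in\Lambda.$$
It follows that $\pi(J)\in\Lambda$ for every divisible $J$. If $J$ is supported on $H$, then also $J+\pi(J)=\sum_TJ(T)\,\partial B_T\in\Lambda$. Hence $J\in\Lambda$. ∎

Call a set of edges *sparse* if it is $n^{O(1)}q^{-m}$-bounded. A sparse set is $o(1)$-bounded.

**Proposition 13.** *There is a sparse set of edges $A\supseteq H$ with the following property. For every divisible set $L\subseteq H$, there is a packing $D_L$ with $\partial D_L=A-L$, each block of which has at most one edge in $H$.*

*Proof.* By (5), only $o(N^{\dim F})$ embeddings of a task send a member of $E$ into a given sparse set. So Lemma 10 with $\eta=\Omega(1)$ has the following consequence.

(†) If each $S\in X_s$ with $s<t$ is an anchor of at most $n^{O(1)}q^{-m}N^{t-s}$ tasks, then their sets $E$ can be embedded disjointly from one another and from any given sparse set, with sparse union.

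Take $Q$ and $M$ from Lemma 6, and put $G_0=M\,\partial Q$. This vector is supported on $H$ and has entries at most $n^{O(1)}$.

**Petals.** For every $T\in H$ and every $c\in\{0,\dots,G_0(T)\}$, take a petal task at $T$. Since $H$ is sparse, (†) applies. It gives blocks $B_{T,c}\supseteq T$, called *petals*, such that the sets $P_{T,c}=\partial B_{T,c}-T$ are disjoint from each other and from $H$, and have sparse union.

**Flowers.** For every $B\in Q$ and every choice $\mathbf c=(c_T)_{T\subseteq B}$ of one petal at each edge of $B$, apply Lemma 8 with $B_T=B_{T,c_T}$. All edges of $B$ lie in $H$, while a petal has only one edge in $H$. So $B\cap B_T=T$, and $\mathcal Y^-$ is a packing. Take the task with $E=\partial\mathcal Y^-$.

Each anchor of this task lies in one of its petals, and each petal belongs to at most $n^{O(1)}$ flowers. If an $s$-space with $s<t$ lies in $B_{T,c}$, then it lies in an edge of $P_{T,c}$. It therefore lies in at most $n^{O(1)}q^{-m}N^{t-s}$ petals. So (†) embeds all flower tasks, with images $E_{B,\mathbf c}$ disjoint from each other, from $H$, and from all $P_{T,c}$.

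By Lemma 8, both $E_{B,\mathbf c}$ and $E_{B,\mathbf c}\cup\bigcup_{T\subseteq B}P_{T,c_T}$ are boundaries of packings. Put
$$A=H\cup\bigcup P_{T,c}\cup\bigcup E_{B,\mathbf c}.$$

**Decomposition.** Let $L\subseteq H$ be divisible. By Lemmas 12 and 6, $L=\partial\Phi$ with $\Phi\in\mathbb Z^Q$ and $\|\Phi\|_\infty\le M$.

For each $T\in H\setminus L$, use the block $B_{T,0}$. This covers $H\setminus L$ and leaves exactly $G_0(T)+L(T)$ unused petals at each $T\in H$.

Consider the multiset with $M+\Phi(B)\ge0$ copies of each $B\in Q$. It has exactly $G_0(T)+L(T)$ members through $T$. For each $T$, match these members bijectively with the unused petals at $T$. This selects distinct flowers $(B,\mathbf c)$ which together contain each unused petal exactly once.

For each selected flower, use the packing with boundary $E_{B,\mathbf c}\cup\bigcup_TP_{T,c_T}$. For each other flower, use the packing with boundary $E_{B,\mathbf c}$. These packings have no edge in $H$, and together with the blocks $B_{T,0}$ already used they form $D_L$. ∎

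## 8. Proof of Theorem 1

Fix $A$ as in Proposition 13. For an integer $a\ge1$, put $g_a=a\mathbf 1-A$. Let $\rho_1=2/3$ and $\rho_2=1/3$.

**Lemma 14.** *There are a constant $\gamma\in(0,1)$ and a partition $X_k=\mathcal B_1\cup\mathcal B_2$ with the following property. Let $j\in\{1,2\}$, let $a\ge1$ be an integer, and let $G\in\mathbb R^{X_t}$ satisfy $|G-g_a|\le\gamma g_a$ pointwise. Then $G=\partial x$ for some $x$ with*
$$0\le x\le\frac{4a}{3\rho_j\lambda_{\max}},$$
*supported on blocks of $\mathcal B_j$ having at most one edge in $A$.*

*Proof.* Independently assign each block to $\mathcal B_j$ with probability $\rho_j$. Since $A$ is sparse, (2) shows that all but a proportion $o(1)$ of the isotropic $k$-spaces and $(k+t)$-spaces through any edge $T$ contain no edge of $A\setminus\{T\}$. By Chernoff's inequality, with probability $1-o(1)$ every $T$ lies in $(\rho_j+o(1))\lambda_{\max}$ such blocks of $\mathcal B_j$.

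Let $\mathcal Z_j(T)$ consist of the isotropic $(k+t)$-spaces through $T$ that contain no edge of $A\setminus\{T\}$ and have all their blocks in $\mathcal B_j$. Its expected size is $\Omega(N^k)$. Reassigning a block $B$ with $\dim(B\cap T)=s$ changes this size by $O(N^s)$, and there are $O(N^{k-s})$ such blocks. The squares of these changes sum to $O(N^{k+t})=O(N^{2k-1})$. By McDiarmid's inequality, the size is at least half its expectation except with probability $e^{-\Omega(N)}$. Fix a partition with both properties for all $T$ and $j$.

For $B\in\mathcal B_j$, put $x^0(B)=a/(\rho_j\lambda_{\max})$ if $B$ has no edge in $A$, and $x^0(B)=(a-1)/(\rho_j\lambda_{\max})$ if it has exactly one. Put $x^0=0$ elsewhere. Then $\|\partial x^0-g_a\|_\infty=o(a)$, so $f=G-\partial x^0$ satisfies $\|f\|_\infty\le2\gamma a$. If $a=1$, then $f$ vanishes on $A$.

Lemma 5, applied to the sets $\mathcal Z_j(T)$, gives $x^1$ with $\partial x^1=f$ and $\|x^1\|_\infty=O(\gamma a/\lambda_{\max})$. Each block in its support belongs to $\mathcal B_j$ and has at most one edge in $A$, and none if $a=1$. On such blocks, $x^0\ge a/(2\rho_j\lambda_{\max})$. For small $\gamma$ we therefore have $|x^1|\le x^0/3$. Take $x=x^0+x^1$. ∎

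We now prove the theorem. Necessity was noted in Section 1. The case $\lambda=0$ is trivial, so by taking complements we may assume that $\lambda$ is admissible and $1\le\lambda\le\lambda_{\max}/2$.

**Step 1: reduction to bounded multiplicities.** Fix an integer $a_0$ with $\gamma(a_0-1)\ge K+1$. If $\lambda\le a_0$, put $D_1=\varnothing$ and $a=\lambda$.

Otherwise put $a=a_0$. Apply Lemma 14 with $j=1$ to $g_{\lambda-a_0}$. The resulting vector has entries in $[0,1]$ because $\lambda\le\lambda_{\max}/2$. Round it to a set $D_1\subseteq\mathcal B_1$.

In both cases, the integer vector $G=g_\lambda-\partial D_1$ satisfies $|G-g_a|\le\gamma g_a$, with $a\le a_0$. In particular, $G$ is nonnegative, has bounded entries, and is positive outside $A$.

**Step 2: an approximate decomposition.** Apply Lemma 14 with $j=2$ to $G$, obtaining $x$ with $0\le x\le1/\Delta_0$, where $\Delta_0=\lambda_{\max}/(4a_0)=\Theta(N^{k-t})$.

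Define a random $K$-uniform hypergraph whose vertices are $G(T)$ copies of each edge $T$. Independently for each block $B$, with probability $\Delta_0x(B)$, add one hyperedge consisting of a uniformly random copy of each edge of $B$.

Since $\partial x=G$, every vertex has expected degree $\Delta_0$. By Chernoff's inequality we may fix an outcome in which all degrees are $(1\pm N^{-1/3})\Delta_0$. Two distinct edges lie in $O(N^{k-t-1})$ blocks, so all codegrees are $O(\Delta_0/N)$.

For $S\in X_{t-1}$, let $V_S$ be the set of copies of edges containing $S$. Then $|V_S|=\Theta(N)$. Let $\omega_S$ assign to each hyperedge its number of vertices in $V_S$. The total weight is $(1\pm N^{-1/3})\Delta_0|V_S|$.

The matching theorem applies with $\Delta=(1+N^{-1/3})\Delta_0$ and $\delta=1/(2k)$. It gives a matching covering all but a proportion $O(N^{-\varepsilon})$ of every $V_S$, where $\varepsilon=1/(100kK^2)$. The matching corresponds to a set $D_2\subseteq\mathcal B_2$ for which $G'=G-\partial D_2$ is nonnegative and $O(N^{-\varepsilon})$-bounded.

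**Step 3: covering the remainder.** Take $G'(T)$ petal tasks at each edge $T$, and permit the embeddings with $\phi(E)\subseteq H$. By Lemma 11 we may take $\eta=q^{-C_1m}$ in Lemma 10, and the anchor condition holds with $\theta=\Theta(N^{-\varepsilon})$. Choosing $\alpha<\varepsilon/(C_1t)$ ensures $\theta(C/\eta)^t\le1$ for large $n$.

We obtain a family $D_3$ of blocks with $\partial D_3=G'+L$, where $L\subseteq H$ is the disjoint union of the sets $\phi(E)$. These blocks are distinct, since for two equal blocks the sets $\phi(E)$ would share at least $K-2\ge1$ edges.

**Step 4: absorption.** We now have
$$\partial(D_1+D_2+D_3)=\lambda\mathbf 1-A+L.$$
The vector $\lambda\mathbf 1$ is divisible by Proposition 3, and $A=\partial D_\varnothing$ is divisible. Hence $L$ is divisible. Proposition 13 gives $D_L$, and
$$\partial(D_1+D_2+D_3+D_L)=\lambda\mathbf 1.$$

It remains to check that no block is repeated. The sets $D_1$ and $D_2$ lie in different parts of the partition. Their blocks have at most one edge in $A$, whereas blocks of $D_3$ and $D_L$ have at least two. Finally, blocks of $D_3$ have at least $K-1\ge2$ edges in $H$, whereas blocks of $D_L$ have at most one.

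The four sets are therefore disjoint, and their union is a $t$-$(n,k,\lambda)$ design. No lower bound on $n$ in the argument depended on $\lambda$. ∎
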